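\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dE}{\mathbb{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Nearly sharp bounds on the volume exponent of directed polymers with non-Gaussian steps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

A directed polymer, in the sense of Imbrie and Spencer \cite{IS}, is a random walk reweighted by the random field that it meets. We study the one-dimensional case of the model of Petermann \cite{Pe} and Mejane \cite{Me}, without assuming that the walk is Gaussian.

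Let $(S_n)$ be a random walk on $\R$ started at $0$, with expectation $\dE$. Its steps have a density $q=e^{-V}$, where
\[
V\in C^2(\R),\qquad \sup|V''|<\infty,\qquad \liminf_{|x|\to\infty}V''(x)>0 .
\]
The density need not be symmetric or unimodal. The environment $(g(k,x))$ is a centred Gaussian field with law $P$, expectation $E$ and covariance
\[
E\,g(k,x)g(l,y)=\ind_{k=l}\,\Gamma(x-y),\qquad \Gamma(x)=\gamma(x/\eps).
\]
Here $0<\eps\le1$, and $\gamma\ge0$ is a smooth covariance function supported in $[-1,1]$ with $\gamma(0)=1$. For $\beta>0$ put $H_n=\beta\sum_{k=1}^n g(k,S_k)$ and
\[
Z_n=\dE e^{H_n},\qquad \av{f}^{(n)}=\frac{\dE (f e^{H_n})}{Z_n},\qquad
p(\theta)=\lim_{n\to\infty}\frac1nE\log\dE e^{H_n+\theta S_n}.
\]
When $p$ is differentiable at $0$, the velocity is $v=p'(0)$; it vanishes if $V$ is even. The volume exponent, as in Piza \cite{Pi}, is
\[
\xi=\inf\Big\{\alpha>0:\ \av{\ind_{\max_{k\le n}|S_k-kv|\le n^\alpha}}^{(n)}\to1\ \text{ in $P$-probability}\Big\}.
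\]

For Gaussian steps, Mejane proved $\xi\le3/4$ in every dimension, and Petermann proved $\xi\ge3/5$ for one particular covariance in dimension one. The predicted one-dimensional value $2/3$ is known for solvable models \cite{BQS,Se}. Mejane's proof rests on a Girsanov transformation which makes $p$ exactly quadratic. For other walks, the corresponding bounds \cite{NP,Pi} require a curvature hypothesis. The recent polynomial improvements of the fluctuation bound in first-passage percolation \cite{BSS,AB} obtain curvature from rotation invariance. For general $V$, Bakhtin and Dow \cite{BD} proved that the shape function is differentiable, and left its curvature open. In planar lattice first-passage percolation, strict convexity for exponential weights is proved in \cite{OA}, and \cite{Sp} reports an unrefereed draft claiming uniform curvature. We use none of these percolation results.

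Our main result removes the Gaussian hypothesis and lowers the exponent, with no curvature assumption. Put $\delta=\beta^2\eps$. Given $V$, $\gamma$ and any $\bar\beta<\infty$, there are $\delta_0,C_0>0$ such that
\begin{equation}\label{main}
\beta\le\bar\beta,\quad \delta\le\delta_0\qquad\Longrightarrow\qquad \frac23\ \le\ \xi\ \le\ \frac23+C_0\,\delta .
\end{equation}
Thus $\xi<3/4$ for every such walk at high temperature. The same is true at every temperature once the walk is sufficiently spread out, since shrinking $\eps$ amounts to dilating the steps. In contrast with the intermediate disorder regime \cite{AKQ}, the parameters stay fixed as $n\to\infty$.

We expect $\xi=2/3$ for all parameters, but do not prove it. Note also that we treat only dimension one, and that our hypothesis on $\Gamma$ is stronger than that of \cite{Me}.

The proof makes the environment periodic with period $L$. We show that the free energy then satisfies a heat equation in the variables $(-1/L,\theta)$, with a nearly constant coefficient. The regularity of its solutions replaces the Girsanov transformation. Corrections of order $1/L$ to the free energy were predicted by Krug and Meakin \cite{KM}; see also \cite{BDe}. The integration by parts of Section 2, and the cancellation due to the exchangeability of two polymers which have met, are adapted from the work of Gu and Quastel \cite{GQ} on the KPZ equation.

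The remaining sections are as follows.
\begin{itemize}
\item Section 2 contains exponential inequalities and an estimate on two polymers in the same environment.
\item Section 3 derives the heat equation and deduces that $p'$ is H\"older continuous with exponent $1-O(\delta)$.
\item Section 4 proves \eqref{main}.
\end{itemize}

\section{Preliminary: two polymers in the same environment}

Choose $\Lambda$ such that $|V''|\le\Lambda$ and $|V-V_0|\le\Lambda$ for some $V_0\in C^2$ with $\Lambda^{-1}\le V_0''\le\Lambda$. (To obtain $V_0$, modify $V'$ on a large interval.) Let $\cV$ be the class of all probability densities with these properties. It is stable under translations and under the tilts
\[
q_\theta(x)=q(x)e^{\theta x-\psi(\theta)},\qquad \psi(\theta)=\log\dE e^{\theta S_1}.
\]
If $q\in\cV$ is centred, then
\begin{equation}\label{gauss}
q(x)\ge ce^{-Cx^2},\qquad q(x)+|q'(x)|+|q''(x)|\le Ce^{-cx^2}.
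\end{equation}
In particular $c\le\psi''\le C$ and $|\psi'''|\le C$.

Throughout, $\beta\le\bar\beta$. The constants $c,C$ and those in $O(\cdot)$ depend only on $\Lambda,\gamma,\bar\beta$, and on the parameter $N$ where it appears. Primed constants may also depend on $\beta$ and $\eps$. All are uniform over $q\in\cV$.

For $L\in[4,\infty)$ we also consider the $L$-periodic environment, whose covariance is $\Gamma_L(x)=\sum_{j\in\mathbb Z}\Gamma(x+jL)$. We set $\Gamma_\infty=\Gamma$. The walk always lives on $\R$. For every $L$ and $u$, the sheared field $g(k,x+ku)$ has the law of $g$. Translating $q$ therefore only adds a drift to the polymer, in law.

Let $Z_n(x)$ be the partition function of the walk started at $x$, and let $Z_n(\mu)=\int Z_n\,d\mu$ for a probability measure $\mu$. We write $\av{\cdot}_{x,x'}$ for the average over two independent polymers $X,Y$ of length $n$, started at $x,x'$ in the same environment, and we put $D_k=Y_k-X_k$. A \emph{weight of order $N\geq1$} is a finite product
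\[
W=\prod_i Z_n(\mu_i)^{\lambda_i},\qquad \lambda_i\in\R,\quad\sum_i|\lambda_i|\le N .
\]
Finally, if $m>0$ and $(\log m)''\ge-K$, then
\begin{equation}\label{semi}
m(x)^2\le e^{Kt^2}m(x+t)m(x-t).
\end{equation}
Every mixture of translates of $q$, or of $q(-\cdot)$, satisfies $(\log m)''\ge-\Lambda$. In particular so does $Z_n(\cdot)$.

\subsection{Exponential inequalities}

The first part of the next lemma is of the type used in \cite{CH,Me}.

\begin{lemma}\label{expo}
Let $g$ be one time slice of the environment.

(i) For probability measures $\mu_i$, and $\sum|\lambda_i|\le N$ with $N\ge1$,
\[
e^{-\beta^2N^2/2}\le E\prod_i\Big(\int e^{\beta g}d\mu_i\Big)^{\lambda_i}\le e^{\beta^2N^2/2}.
\]

(ii) If $\mu,\mu'$ have densities whose logarithms have second derivative at least $-2\Lambda$, then for all $y,y'$,
\[
E\,\frac{e^{\beta g(y)+\beta g(y')}}{\int e^{\beta g}d\mu\int e^{\beta g}d\mu'}=e^{\beta^2\Gamma_L(y-y')}\,(1+O(\delta)).
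\]
\end{lemma}

\begin{proof}
(i) Jensen's inequality gives $E(\int e^{\beta g}d\mu_i)^{\pm N}\le e^{\beta^2N^2/2}$. The upper bound follows by H\"older's inequality, and the lower bound from $EU\ge1/E(U^{-1})$.

(ii) By \eqref{semi}, the density $m$ of $\mu$ satisfies $m(x)\le C\int_{x-1}^{x+1}m$. Hence $\int\Gamma_L(x-u)\mu(du)\le C\eps$ for all $x$. By the Cameron--Martin formula, the expectation equals $e^{\beta^2\Gamma_L(y-y')}E[1/(UU')]$, where
\[
U=\int\exp\big(\beta g(u)-\tfrac12\beta^2+\beta^2\Gamma_L(u-y)+\beta^2\Gamma_L(u-y')\big)\mu(du)
\]
and $U'$ is defined with $\mu'$. We have $EU=1+O(\delta)$. The Gaussian Poincar\'e inequality in $L^8$ and Minkowski's inequality give
\[
\|U-EU\|_8^2\le C\beta^2\iint\Gamma_L(u-u')\mu(du)\mu(du')\le C\delta .
\]
So $R=UU'$ satisfies $ER=1+O(\delta)$ and $\|R-1\|_4^2\le C\delta$. Also $\|R^{-1}\|_2\le C$ by (i). It remains to write $R^{-1}=1-(R-1)+(R-1)^2/R$.
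\end{proof}

We shall use (i) in the following form. Let $W$ be a weight of order $N$ and $A\ge0$ a function of the two paths. Then \emph{$E[W\av{A}_{x,x'}]$ changes by a bounded factor when one slice of the environment is replaced by zero.} Indeed, freeze the two paths and the other slices. The ratio of the two integrands is then a product as in (i), of order $N+4$.

\subsection{An integration by parts estimate}

The following deterministic lemma says that two paths which are close at one step have a comparable chance of being exchanged at the next.

\begin{lemma}\label{two}
Let $b>0$ have at most exponential growth and satisfy $(\log b)''\ge-\Lambda$. Put $b_1(w)=\int q(y-w)b(y)dy$. For $z,z'\in\R$ let $r=z'-z$ and
\begin{align*}
I(s)&=\int q(w-z)q(w+s-z')\,b_1(w)b_1(w+s)\,dw,\\
\mathcal K(w,w')&=\iint_{|y-y'|\le1}\min\{q(y-w)q(y'-w'),\,q(y'-w)q(y-w')\}\,b(y)b(y')\,dy\,dy'.
\end{align*}
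Then for $|s|\le1$,
\[
I(s)\le Ce^{-cr^2}\iint q(w-z)q(w'-z')\,\mathcal K(w,w')\,dw\,dw'.
\]
\end{lemma}

\begin{proof}
Both sides change by bounded factors if $q$ is replaced by $e^{-V_0}$, so we assume $V=V_0$. Let $q_2=q*q$ and $A(y)=b(y)\sqrt{q_2(y-z)q_2(y-z')}$. The bridge density $w\mapsto q(w-z)q(y-w)/q_2(y-z)$ is symmetric about $(z+y)/2$, and its logarithm has second derivative in $[-2\Lambda,-2/\Lambda]$. It is therefore at most $Ce^{-c(w-(z+y)/2)^2}$.

Write $I(s)=\iint b(y)b(y')J(y,y')\,dy\,dy'$, where
\[
J(y,y')=\int q(w-z)q(y-w)\,q(w+s-z')q(y'-w-s)\,dw .
\]
With $t=y'-y$, the bridge bound gives
\[
J(y,y')\le Cq_2(y-z)q_2(y'-z')e^{-c(r+t)^2}.
\]
Exchanging $y$ and $y'$ changes the integrand of $J$ by a factor at most $e^{\Lambda|t|}$. Hence also
\[
J(y,y')\le Ce^{\Lambda|t|}q_2(y'-z)q_2(y-z')e^{-c(r-t)^2}.
\]
Taking the geometric mean, $b(y)b(y')J(y,y')\le CA(y)A(y')e^{-c(r^2+t^2)}$. Thus $I(s)\le Ce^{-cr^2}\|A\|_2^2$.

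Next put $a(y)=b(y)\sqrt{q(y-w)q(y-w')}$. The integrand of $\mathcal K$ is at least $a(y)a(y')e^{-\Lambda|w-w'||y-y'|/2}$. By \eqref{semi}, $a(y)a(y')\ge c\,a((y+y')/2)^2$ when $|y-y'|\le1$. So
\[
\mathcal K(w,w')\ge\frac{c\,\|a\|_2^2}{1+|w-w'|}.
\]
Integrate this against $q(w-z)q(w'-z')$. For fixed $y$, the variables $w,w'$ become the midpoints of independent bridges from $z$ and $z'$ to $y$, so the mean of $|w-w'|$ is at most $|r|/2+C$. By Jensen's inequality the result is at least $c\|A\|_2^2/(1+|r|)$.
\end{proof}

\begin{proposition}\label{impulse}
For all $n\ge1$, $L\in[4,\infty]$, $x,x'\in\R$ and every weight $W$ of order $N$,
\[
\Big|\sum_{k=1}^nE\big[W\av{\Gamma_L'(D_k)}_{x,x'}\big]\Big|\le C\eps\,EW .
\]
\end{proposition}

\begin{proof}
Add to both paths an $(n+1)$-th step with no environment. We kill the pair at a random time $T$, using independent coins. If $|D_k-jL|\le1$ for some integer $j$ (only $j=0$ when $L=\infty$), the killing probability at step $k$ is
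\begin{equation}\label{kill}
\kappa_k=\min(1,R_k),\qquad
R_k=\frac{q(Y_k-jL-X_{k-1})\,q(X_k+jL-Y_{k-1})}{q(X_k-X_{k-1})\,q(Y_k-Y_{k-1})}.
\end{equation}
Otherwise $\kappa_k=0$.

Replace $(X_i,Y_i)$ by $(Y_i-jL,X_i+jL)$ for all $i\ge k$. By periodicity, this multiplies the Gibbs density by $R_k$, and it turns $R_k$ into $1/R_k$. It therefore preserves the Gibbs measure restricted to $\{T=k\}$. It also changes the sign of $\Gamma_L'(D_i)$ for $i\ge k$. Hence
\[
\av{\Gamma_L'(D_i)}=\av{\Gamma_L'(D_i)\,\Pi_i\,(1-\kappa_i)},\qquad \Pi_i=\prod_{k<i}(1-\kappa_k).
\]
If $\Gamma_L'(D_i)\ne0$, then $|D_i-jL|\le\eps$ for some $j$, and $1-\kappa_i\le|\log R_i|\le\Lambda\eps|D_{i-1}-jL|$. Since $|\Gamma_L'|\le C/\eps$,
\[
|\av{\Gamma_L'(D_i)}|\le C\sum_j\av{\Pi_i\,|D_{i-1}-jL|\,\ind_{|D_i-jL|\le\eps}}.
\]

Multiply by $W$ and take expectations. Remove the slices $i$ and $i+1$, and condition on the paths up to time $i-1$. Apply Lemma \ref{two} with $(z,z')=(X_{i-1},Y_{i-1}-jL)$, taking for $b$ the partition function of the steps after time $i+1$. After restoring the two slices, the $j$-th term is at most
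\[
C\eps\,E\big[W\av{\Pi_i\,\kappa_{i+1}\ind_{|D_{i+1}-jL|\le1}}\big].
\]
Finally $\av{\Pi_i\kappa_{i+1}}\le\av{\ind_{T\in\{i,i+1\}}}$, and these quantities sum over $i$ to at most $2$.
\end{proof}

\begin{corollary}\label{lip}
Uniformly in $n\ge0$ and $L\in[4,\infty]$:

(i) $E\big(Z_n(y)/Z_n(x)\big)^s\le\exp(C\delta s^2|y-x|)$ for $|s|\le1$;

(ii) for all $\mu,\mu'$, the function $\displaystyle(y,y')\mapsto\log E\frac{Z_n(y)Z_n(y')}{Z_n(\mu)Z_n(\mu')}$ is $C\delta$-Lipschitz.
\end{corollary}

\begin{proof}
We have $\partial_x\log Z_n(x)=\beta\sum_k\av{\partial_xg(k,X_k)}_x$. For a weight $W$ of order $N$, Gaussian integration by parts gives
\[
E[W\partial_x\log Z_n(x)]=-\beta^2\sum_i\lambda_i\int\mu_i(dx')\sum_{k=1}^nE\Big[W\frac{Z_n(x')}{Z_n(\mu_i)}\av{\Gamma_L'(D_k)}_{x,x'}\Big].
\]
The terms coming from the Gibbs density of $X$ itself vanish because $\Gamma_L'$ is odd. All the moments needed are finite by Lemma \ref{expo}. Now $WZ_n(x')/Z_n(\mu_i)$ is a weight of order $N+2$, and its $\mu_i$-average is $W$. Proposition \ref{impulse} yields
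\[
|E[W\partial_x\log Z_n(x)]|\le C\delta\sum_i|\lambda_i|\;EW .
\]
Both assertions follow by differentiating in $y$ or $y'$.
\end{proof}

\section{A first result: regularity of the free energy}

Let $F_n(L,\theta)=E\log\dE e^{H_n+\theta S_n}$ in the $L$-periodic environment. By Jensen's inequality, $F_n$ is superadditive in $n$ and
\begin{equation}\label{crude}
n\psi(\theta)\le F_n(L,\theta)\le n\psi(\theta)+n\beta^2/2 .
\end{equation}
Put $p_L=\lim_nF_n(L,\cdot)/n=\sup_nF_n(L,\cdot)/n$, so that $p_\infty=p$.

\begin{theorem}\label{curv}
There are $\delta_0,C_1>0$ such that the following holds for $\delta\le\delta_0$, with $\rho=1-C_1\delta\ge1/2$. The function $p$ is differentiable, and
\begin{align}
|p'(\theta)-p'(\theta')|&\le C'|\theta-\theta'|^\rho&&\text{for }|\theta-\theta'|\le1,\label{holder}\\
p(0)-p_L(0)&\ge c'/L&&\text{for }L\ge4.\label{finite}
\end{align}
\end{theorem}

We first sharpen Proposition \ref{impulse}. Let $\sigma^2$ be the variance of $q$, and let
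\[
G=e^{\beta^2\Gamma}-1,\qquad M=\int G .
\]
Then $c\delta\le M\le C\delta$. Note that the next statement involves $\Gamma'$, and not $\Gamma_L'$.

\begin{proposition}\label{cross}
There is a constant $a>0$ such that, for $\delta$ small enough, $L\ge4$, $n\ge1$ and $x>0$,
\[
-\beta^2\sum_{k=1}^nE\av{\Gamma'(D_k)}_{0,x}
=\frac M{\sigma^2}(1+O(\delta))\,E\av{\ind_{D_n<0}}_{0,x}
+O\Big(e^{-ax}+E\av{e^{-a|D_n|}}_{0,x}\Big).
\]
\end{proposition}

\begin{proof}
We may take $q$ centred. Kill the pair as in \eqref{kill}, but only for $j=0$. Let $\bP,\bE$ refer to the joint law of the environment, the paths and the coins. On $\{T=k\}$, each $D_i$ with $i\ge k$ has a symmetric law. Hence, with $\pi=\bP(D_n<0)$,
\begin{equation}\label{sym}
\bP(T\le n)\le2\pi,\qquad \bE f(D_i)=\bE[f(D_i);T>k]\quad\text{for $f$ odd and bounded, } i\ge k .
\end{equation}
Let $\zeta$ be the difference of two independent steps, and $K_0f(r)=\dE f(r+\zeta)$.

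\smallskip
\emph{Step 1: a Poisson equation.} The function $\varphi(\omega)=\dE e^{i\omega\zeta}$ is entire. By \eqref{gauss}, $|\varphi(\omega)|\le C(1+|\omega|)^{-4}$ and $|\varphi'(\omega)|\le C$ for $|\operatorname{Im}\omega|\le1$. Near zero, $1-\varphi(\omega)=\sigma^2\omega^2+O(|\omega|^4)$. On the real axis, $1-\varphi(\omega)\ge c\min(1,\omega^2)$, because the density of $\zeta$ is bounded below on $[-1,1]$. Consequently $|1-\varphi(\omega)|\ge c\min(1,|\omega|^2)$ in a strip $|\operatorname{Im}\omega|\le a$, with $a\in(0,1]$ depending only on $\Lambda$.

Let $\Psi$ be the odd function whose derivative has Fourier transform
\[
\frac{\omega^2\varphi(\omega)\widehat G(\omega)}{1-\varphi(\omega)} .
\]
This is $O(\delta(1+|\omega|)^{-2})$ in the strip, and equals $M/\sigma^2$ at zero. Shifting the contour, we obtain, with $\chi_a(r)=e^{-a|r|}$,
\begin{equation}\label{poisson}
\Psi-K_0\Psi=-K_0G',\qquad \Big|\Psi-\frac M{2\sigma^2}\sgn\Big|\le C\delta\,\chi_a .
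\end{equation}

\smallskip
\emph{Step 2: the law of one step.} Let $k<n$. Condition on the $\sigma$-field $\cG_k$ of the first $k$ slices, and on the paths and coins up to time $k$. Write $(z,z')=(X_k,Y_k)$ and $r=z'-z$. Let $b$ be the partition function of the steps after time $k+1$. The conditional density of $(X_{k+1},Y_{k+1})$ is $q(y-z)q(y'-z')\Phi(y,y')$, where $\Phi$ is proportional to the symmetric function
\[
E\left[\frac{e^{\beta g(k+1,y)+\beta g(k+1,y')}\,b(y)b(y')}{\int u\,b\,e^{\beta g(k+1,\cdot)}\ \int u'\,b\,e^{\beta g(k+1,\cdot)}}\,\middle|\,\cG_k\right].
\]
Here $u,u'$ are $\cG_k$-measurable mixtures of translates of $q$.

Integrate first over the slice $k+1$, using Lemma \ref{expo}(ii) with densities proportional to $ub$ and $u'b$. Then integrate over $b$, using Corollary \ref{lip}(ii). This gives, up to a normalising factor,
\begin{equation}\label{Phi}
\Phi(y,y')=e^{\beta^2\Gamma_L(y-y')}\exp\big(O(\delta(1+|y-z|+|y'-z'|))\big).
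\end{equation}
Since $\iint q(y-z)q(y'-z')\Gamma_L(y-y')\,dy\,dy'\le C\eps$, the normalising factor is $1+O(\delta)$. So \eqref{Phi} holds as written.

Denote by $Kf$ the conditional expectation of $f(D_{k+1})$. By \eqref{Phi} and \eqref{gauss},
\[
\iint q(y-z)q(y'-z')\,|\Phi-1|\,e^{|y-z|+|y'-z'|}\,dy\,dy'\le C\delta .
\]
By \eqref{poisson}, $|\Psi(r+s)-\frac M{2\sigma^2}\sgn r|\le C\delta\chi_a(r)e^{a|s|}$ for all $s$. Hence
\begin{equation}\label{pert}
|K\chi_a-K_0\chi_a(r)|\le C\delta\,\chi_a(r),\qquad |K\Psi-K_0\Psi(r)|\le C\delta^2\chi_a(r).
\end{equation}
Now take $f=-\beta^2\Gamma'$. As $f$ is odd and $\Phi$ is symmetric,
\[
Kf=\frac12\iint\big[q(y-z)q(y'-z')-q(y'-z)q(y-z')\big]f(y'-y)\,\Phi(y,y')\,dy\,dy'.
\]
On the support of $f$ we have $\Gamma_L=\Gamma$, and the bracket is at most $C\eps\,e^{-c(y-z)^2-c(y-z')^2}$ in absolute value. Moreover $\int|f|\le C\beta^2$ and $fe^{\beta^2\Gamma}=-G'$. So \eqref{Phi} gives
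\begin{equation}\label{Kf}
Kf=-K_0G'(r)+O(\delta^2\chi_a(r)).
\end{equation}

\smallskip
\emph{Step 3: time spent near the diagonal.} Let $\nu_k=\bE[\chi_a(D_k);T>k]$. As $|r|\to\infty$, the ratio $K_0\chi_a(r)/\chi_a(r)$ tends to $\dE e^{a\zeta}\ge1+a^2\sigma^2$, uniformly over $\cV$. By \eqref{pert} there is therefore a constant $R$ such that, for small $\delta$,
\[
K\chi_a\ge(1+c)\chi_a(r)-C\ind_{|r|\le R}.
\]
If $|r|\le R$, then by \eqref{Phi} the pair is killed at the next step with conditional probability at least $c$. It follows that
\[
\nu_{k+1}\ge(1+c)\nu_k-C\,\bP(T=k+1).
\]
Summing and using \eqref{sym}, we get
\begin{equation}\label{green}
\sum_{k<n}\nu_k\le C\big(\pi+\bE\chi_a(D_n)\big).
\end{equation}

\smallskip
\emph{Step 4: summation.} By \eqref{Kf}, \eqref{poisson} and \eqref{pert}, we have $Kf=\Psi(r)-K\Psi+O(\delta^2\chi_a(r))$. Integrate over $\{T>k\}$ and use \eqref{sym}:
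\[
\bE f(D_{k+1})=\bE\Psi(D_k)-\bE\Psi(D_{k+1})+O(\delta^2\nu_k).
\]
Sum over $k<n$. The errors are controlled by \eqref{green}. By \eqref{poisson},
\[
\Psi(x)-\bE\Psi(D_n)=\frac M{\sigma^2}\,\pi+O\big(\chi_a(x)+\bE\chi_a(D_n)\big).
\]
Since $M\ge c\delta$, the proposition follows.
\end{proof}

We can now state the heat equation. Primes on $F_n$ denote derivatives in $\theta$.

\begin{proposition}\label{heat}
For $\delta$ small enough, $L\in[4,\infty)$, $n\ge1$ and $\theta\in\R$,
\[
L^2\partial_LF_n=\frac{M}{2\psi''(\theta)}(1+O(\delta))\,F_n''+O\Big(L^2\big(1+\sqrt{F_n''}\big)\Big).
\]
Moreover $p_L\le p$, and $p_L\to p$ pointwise as $L\to\infty$.
\end{proposition}

\begin{proof}
All the averages below are taken with the step density $q_\theta$, whose variance is $\psi''(\theta)$. Interpolate between independent environments with periods $L$ and $L'$, and let $\av{\cdot}_t$ refer to two polymers started at $0$ in the interpolated field. Gaussian integration by parts gives
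\begin{equation}\label{interp}
F_n(L',\theta)-F_n(L,\theta)=-\frac{\beta^2}2\int_0^1\sum_{k=1}^nE\av{(\Gamma_{L'}-\Gamma_L)(D_k)}_t\,dt .
\end{equation}
The measure $E\av{\cdot}_t$ has a density at most $e^{Cn}$ with respect to the law of two free walks, and this density is continuous in $L'$. So dominated convergence applies to \eqref{interp}.

Take $L'=\infty$. As $\Gamma_L\ge\Gamma$ and $\Gamma_L\to\Gamma$, we find that $F_n(L,\theta)\le F_n(\infty,\theta)$ and $F_n(L,\theta)\to F_n(\infty,\theta)$. Since $p_L=\sup_nF_n(L,\cdot)/n$, this proves the last assertion.

Next let $L'\to L$. We have $\partial_L\Gamma_L(x)=\sum_jj\,\Gamma'(x+jL)$. By symmetry and periodicity,
\[
\partial_LF_n=-\beta^2\sum_{j\ge1}j\sum_{k=1}^nE\av{\Gamma'(D_k)}_{0,jL}.
\]
Apply Proposition \ref{cross} to each $j$. The variable $D_n$ under $\av{\cdot}_{0,jL}$ has the law of $D_n+jL$ under $\av{\cdot}_{0,0}$. Under the latter measure, $D_n$ is symmetric and $E\av{D_n^2}_{0,0}=2F_n''$. It remains to observe that, for real $d$,
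\[
\sum_{j\ge1}j\,\ind_{|d|>jL}=\frac{d^2}{2L^2}+O(1+|d|),\qquad \sum_{j\ge1}j\,e^{-a|d+jL|}\le C(1+|d|).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{curv}]
Since $\cV$ is stable under tilts and translations, \eqref{holder} will follow if we prove, for centred $q$, that the measure $p''$ satisfies
\begin{equation}\label{mass}
p''([-h,h])\le C'h^\rho,\qquad 0<h\le1 .
\end{equation}
Put $s=1/L$. Proposition \ref{heat} reads
\[
\partial_sF_n=-\mathcal D F_n''+\mathcal R,\qquad |\mathcal R|\le Cs^{-2}\big(1+\sqrt{F_n''}\big),
\]
where $0\le\mathcal D\le C$ for all $\theta$. As $\psi''\ge c$ and $|\psi'''|\le C$, there are constants $A=M(1+C\delta)/(2\psi''(0))$ and $C_1$ such that
\[
\rho A\le\mathcal D\le A\qquad\text{for }|\theta|\le\delta .
\]
For $0\le s\le1/4$ define
\[
U(s,\theta)=\tau^{-\rho/2}\exp\Big(-\frac{\theta^2}{4A\tau}\Big),\qquad \tau=s+h^2 .
\]
Then
\[
\partial_sU-\mathcal D\,\partial_\theta^2U=U\left[\frac{\mathcal D/A-\rho}{2\tau}+\Big(1-\frac{\mathcal D}A\Big)\frac{\theta^2}{4A\tau^2}\right].
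\]
This is nonnegative for $|\theta|\le\delta$. For $|\theta|>\delta$ it is at least $-C'e^{-c'\theta^2}$, uniformly in $s$ and $h$.

Let $J(s)=\int UF_n''\,d\theta=\int F_n\,\partial_\theta^2U\,d\theta$, with $F_n$ evaluated at $L=1/s$. By \eqref{crude} and convexity, $\int_t^{t+1}F_n''\le Cn(1+t^2)$. Hence $J(1/4)\le C'n$. Moreover, for $s\in[s_0,1/4]$,
\[
J'(s)=\int(\partial_sU-\mathcal D\,\partial_\theta^2U)F_n''\,d\theta+\int\mathcal R\,\partial_\theta^2U\,d\theta\ \ge\ -C'n-C'(s_0,h)\sqrt n .
\]
Thus $\limsup_nJ(s_0)/n\le C'$, that is, $\int p_{1/s_0}\,\partial_\theta^2U(s_0,\cdot)\le C'$. Letting $s_0\to0$ gives $\int U(0,\theta)\,p''(d\theta)\le C'$. Since $U(0,\theta)\ge c'h^{-\rho}$ on $[-h,h]$, this is \eqref{mass}.

For \eqref{finite} we use a shear, as in \cite{BD}. Replacing $q$ by $q(\cdot-u)$ changes $F_n(L,\theta)$ into $F_n(L,\theta)+nu\theta$. The function $u\mapsto-V(x-u)+\Lambda u^2/2$ is convex. By H\"older's inequality,
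\[
(u,\theta)\mapsto F_n(L,\theta)+nu\theta+n\Lambda u^2/2
\]
is therefore convex. Its Hessian determinant gives $F_n''\ge n/\Lambda$. For fixed $L$ and large $n$, Proposition \ref{heat} then yields $\partial_LF_n\ge c'n/L^2$ on $[L,2L]$. Hence $p(0)-p_L(0)\ge p_{2L}(0)-p_L(0)\ge c'/L$.
\end{proof}

\section{The maximal deviation}

We return to the non-periodic environment and prove \eqref{main}.

\begin{theorem}\label{max}
Let $\delta\le\delta_0$, and let $\rho$ be as in Theorem \ref{curv}. For every $\alpha>2/(2+\rho)$, $P$-almost surely,
\[
\av{\ind_{\max_{k\le n}|S_k-kv|>n^\alpha}}^{(n)}\longrightarrow0
\qquad\text{and}\qquad \log Z_n-np(0)=O(n^{\alpha/2}).
\]
For $\alpha<2/3$, the first convergence fails, even in probability.
\end{theorem}

Since $2/(2+\rho)\le2/3+C_1\delta$, this implies \eqref{main}. In this section, constants may also depend on $\beta$, $\eps$ and the exponents. A sequence is \emph{negligible} if it is $O(n^{-K})$ for every $K$, uniformly over $\cV$. We write $h_n(x)=\log Z_n(x)$; this is a stationary process in $x$.

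\begin{lemma}\label{profile}
For every $\eta>0$, each moment of
\[
\sup_{x\in\R}\frac{|h_m(x)-h_m(0)|}{(1+|x|)^{1/2+\eta}}
\]
is bounded uniformly in $m\ge0$ and $q\in\cV$.
\end{lemma}

\begin{proof}
For integers $i\ne0$, Corollary \ref{lip}(i) with $s=\pm|i|^{-1/2}$ gives $\|h_m(i)-h_m(0)\|_r\le C_r|i|^{1/2}$ for all $r$. Summing $r$-th moments, with $r\eta>1$, handles the supremum over integers. As $h_m''\ge-\Lambda$, the values of $|h_m-h_m(0)|$ on $[i,i+1]$ are at most $C$ plus three times the largest of its values at $i-1,i,i+1$.
\end{proof}

Given $\alpha$, let $\widetilde Z_n$ be the partition function restricted to paths with $\max_{k\le n}|S_k-kv|\le n^\alpha$, and put
\[
e_n(\alpha)=E(1-\widetilde Z_n/Z_n).
\]
We first show that confinement implies concentration.

\begin{lemma}\label{conc}
Let $0<\alpha\le3/2$ and suppose that $e_n(\alpha)\to0$. For every $\eta>0$,
\[
P\big(|\log Z_n-np(0)|>n^{\alpha/2+\eta}\big)\le Ce_n(\alpha)+O(n^{-K})\quad\text{for all }K,
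\]
and the same holds for $\widetilde Z_n$. The bounds are uniform over $\cV$ if the hypothesis is.
\end{lemma}

\begin{proof}
We may assume $\eta<1/4$. Put $t_n=n^{\alpha/2+\eta/2}$, and note that $P(\widetilde Z_n<Z_n/2)\le2e_n(\alpha)$. The translate of $\widetilde Z_n$ by $2n^\alpha+2$ in space is an independent copy of $\widetilde Z_n$. By Lemma \ref{profile}, their logarithms differ by at most $t_n$, except with probability $4e_n(\alpha)$ plus a negligible term. Let $m_n$ be a median of $\log\widetilde Z_n$. By symmetrisation, both $\log\widetilde Z_n$ and $\log Z_n$ are within $2t_n$ of $m_n$, except with probability $Ce_n(\alpha)$ plus a negligible term.

To locate $m_n$ we use a standard doubling argument. Write
\[
Z_{2n}=Z_n\av{e^{\tilde h(S_n)}}^{(n)},
\]
where $\tilde h$ is an independent copy of $h_n$. With probability tending to one, the Gibbs measures of lengths $n$ and $2n$ both give mass at least $1/2$ to $\{|S_n-nv|\le(2n)^\alpha\}$. By Lemma \ref{profile} we then have, with probability tending to one,
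\[
|\log Z_{2n}-\log Z_n-\tilde h(nv)|\le t_n .
\]
So $|m_{2n}-2m_n|\le Ct_n$ for large $n$. The Poincar\'e inequality gives $\operatorname{Var}\log Z_n\le\beta^2n$, whence $m_n/n\to p(0)$. Therefore
\[
|m_n-np(0)|\le C\sum_{i\ge0}2^{-i}t_{2^in}\le Ct_n.\qedhere
\]
\end{proof}

Conversely, concentration and \eqref{holder} improve the confinement. Put $\chi=1/(2+\rho)$.

\begin{proposition}\label{boot}
Let $2\chi\le\alpha\le3/2$. If $e_n(\alpha)$ is negligible, then so is $e_n(\alpha')$ for every $\alpha'>\alpha/2+\chi$.
\end{proposition}

\begin{proof}
Take $0<\eta<\alpha'-\alpha/2-\chi$, and set $t=n^{\alpha/2+\eta}$ and $\theta=n^{-\chi}$. Apply Lemma \ref{conc} to $q$, $q_\theta$ and $q_{-\theta}$. Outside an event of negligible probability,
\[
\big|\log\dE e^{H_k+\vartheta S_k}-kp(\vartheta)\big|\le t\qquad\text{for all }k\le n,\ \vartheta\in\{0,\pm\theta\}.
\]
For $k\le n^{1/10}$ we use instead the bound $EZ_k^{\pm1}\le e^{\beta^2k/2}$ for these three densities, together with \eqref{crude}.

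By \eqref{holder},
\[
k\big(p(\pm\theta)-p(0)\mp\theta v\big)\le Cn\theta^{1+\rho}=Cn^\chi\le Ct .
\]
Hence, with $u_k=|S_k-kv|$,
\[
\av{e^{\theta u_k}}^{(k)}\le e^{Ct}\qquad\text{for all }k\le n.
\]

The law of $S_k$ under $\av{\cdot}^{(n)}$ is its law under $\av{\cdot}^{(k)}$ reweighted by $e^{\tilde h(S_k)}$, where $\tilde h$ is a copy of $h_{n-k}$. For small $\eta'>0$, Lemma \ref{profile} shows that, outside an event of negligible probability, for all $k\le n$ and $x\in\R$,
\[
|\tilde h(x)-\tilde h(kv)|\le n^{\eta'}(1+|x-kv|)^{1/2+\eta'}\le\tfrac14\theta|x-kv|+t .
\]
The second inequality holds for large $n$ because $t\ge n^\eta/\theta$. By Jensen's inequality,
\[
\av{e^{\theta u_k/2}}^{(n)}\le e^{2t}\,\frac{\av{e^{3\theta u_k/4}}^{(k)}}{\av{e^{-\theta u_k/4}}^{(k)}}\le e^{2t}\av{e^{\theta u_k}}^{(k)}\le e^{Ct}.
\]
Thus $\av{\ind_{\max_ku_k>n^{\alpha'}}}^{(n)}\le n\exp(Ct-\theta n^{\alpha'}/2)$, which is negligible by the choice of $\eta$.
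\end{proof}

\begin{proof}[Proof of Theorem \ref{max}]
By \eqref{crude} and convexity, $|v-\dE S_1|\le C$. Under the law of the free walk, the event $\max_{k\le n}|S_k-kv|>n^{3/2}$ therefore has probability at most $Ce^{-cn^2}$. The averaged Gibbs measure has density at most $e^{Cn}$ with respect to this law, so $e_n(3/2)$ is negligible.

Iterating Proposition \ref{boot} finitely many times, we find that $e_n(\alpha)$ is negligible for every $\alpha>2\chi=2/(2+\rho)$. The two almost sure statements follow from Lemma \ref{conc} and the Borel--Cantelli lemma.

For the lower bound, suppose that $e_n(\alpha)\to0$ for some $\alpha\in(0,2/3)$, and put $L=2n^\alpha+4$. Then $\Gamma_L=\Gamma$ on $[-2n^\alpha,2n^\alpha]$, so $\widetilde Z_n$ has the same law in the $L$-periodic and the non-periodic environments. By Lemma \ref{conc}, the logarithm of the periodic partition function is at least $np(0)-n^{\alpha/2+\eta}$ with probability tending to one.

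This logarithm is a continuous convex function of a Gaussian vector. By Kwapie\'n's theorem \cite{Kw}, the mean of such a function is at least its median. For large $n$ we obtain
\[
np_L(0)\ge F_n(L,0)\ge np(0)-n^{\alpha/2+\eta}.
\]
Together with \eqref{finite}, this gives $n^{1-\alpha}\le Cn^{\alpha/2+\eta}$ for every $\eta>0$, which contradicts $\alpha<2/3$.
\end{proof}

\begin{remark}
The upper bound uses the smallness of $\delta$ only through \eqref{holder}. For Gaussian steps, the shear invariance of \cite{Me} gives \eqref{holder} with $\rho=1$ for $q$ and all its tilts, so the same proof yields $\xi\le2/3$ for all $\beta$. For other walks, the gap $C_0\delta$ in \eqref{main} comes entirely from the possible oscillation of the coefficient in Proposition \ref{heat}.
\end{remark}

\end{document}
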